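\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Factorial lower bounds for unirulings of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a very general complex hypersurface $X$ of dimension $n$ and degree $d\le n$, we show that the covering of $X$ by lines, which has degree $d!$, is asymptotically optimal when $\log n=o(d)$: every dominant map from a ruled $n$-fold to $X$ has degree at least $(d!)^{1-o(1)}$. For all $n\geq 41$, the degree of such a map is divisible by $(\lfloor d/2\rfloor-1)!$. The same bounds hold for unirational parametrizations. Earlier lower bounds were at most exponential in $d$. We also show that, for the generic hypersurface of degree $d\le n$, the greatest common divisor of the degrees of all unirulings is exactly $d!$.
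\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The degree of a uniruling}

Let $V$ be a variety of dimension $n$ over a field $k$. A \emph{uniruling} of $V$ is a dominant rational map
\[
W\times\PP^1\dashrightarrow V,
\]
where $W$ is a $k$-variety of dimension $n-1$. Varieties are integral, but not necessarily geometrically integral. The \emph{uniruling index} $u(V)$ is the greatest common divisor of the degrees of all unirulings, with $u(V)=0$ if there are none. It is a birational invariant. It equals $1$ if $V$ is ruled, and it divides the degree of every unirational parametrization $\PP^n\dashrightarrow V$.

Let $X\subset\PP^{n+1}_{\CC}$ be a very general hypersurface of degree $d$. By this we mean that the coefficients of its equation are algebraically independent over $\QQ$. Unirulings of $X$ exist exactly in the Fano range $d\le n+1$. The following results are related to their degrees.
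\begin{enumerate}
\item Unirulings: Koll\'ar \cite[Theorem 4.3]{Kol95} proved that a prime $p$ divides $u(X)$ if $d\ge p\lceil (n+3)/(p+1)\rceil$. Chen--Stapleton \cite{CS21} used divisibility of this kind to study rational endomorphisms.
\item Torsion orders: the torsion order of $X$ also divides the degree of every unirational parametrization. It divides $d!$ by a construction of Roitman, see \cite{CL}. Chatzistamatiou--Levine \cite{CL} gave lower bounds, and Schreieder \cite{Sch} proved that it is divisible by every $m\le d-\log_2 n$. The range of dimensions was enlarged in \cite{LS}.
\item Bounds independent of the dimension: Hotchkiss \cite{Hot} proved that $X$ has no decomposition of the diagonal if $d\ge5$. Quartics were treated by B\"ohning--Graf von Bothmer--Pirutka--Zhang \cite{BBPZ}.
\item Maps in the opposite direction: the degrees of maps from $X$ to ruled varieties are bounded below in \cite{CS20} and \cite{Fia}.
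\end{enumerate}

\subsection{The uniruling by lines}

If $d\le n$, then the lines on $X$ which satisfy suitable linear conditions form a covering family with $d!$ members through a general point. Hence $u(X)$ divides $d!$. On the other hand, the lower bounds in (1) and (2) are divisors of
\[
\operatorname{lcm}(1,\ldots,d)=e^{d+o(d)},
\]
whereas $d!=e^{d\log d+O(d)}$.

The construction by lines also works for the \emph{generic} hypersurface, whose coefficients are indeterminates and whose ground field is generated by them. This leaves two questions.

\begin{question}\label{q-generic}
Is the uniruling index of the generic hypersurface of degree $d\le n$ equal to $d!$?
\end{question}

\begin{question}\label{q-growth}
Does the least degree of a uniruling of a very general complex Fano hypersurface grow like $d!$? Or can curves of higher degree do substantially better than lines?
\end{question}

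We explain where a factorial lower bound comes from. Write $v_p$ for the $p$-adic valuation. Legendre's formula is the recursion
\begin{equation}\label{legendre}
v_p(d!)=l+v_p(l!),\qquad l=\lfloor d/p\rfloor .
\end{equation}
Specialize the generic hypersurface of degree $d$ to the affine hypersurface
\[
h(x_1^p,\ldots,x_{n+1}^p)=0
\]
in characteristic $p$, where $h$ is generic of degree $l$. Each point of this hypersurface gives a linear relation among the coefficients of $h$ over the field of $p$-th powers. The generic point gives one relation, but a rational curve gives at least $l+1$ independent relations. This forces a factor $p^l$ into the degree of every uniruling. After this factor is removed by Frobenius descent, we are left with a uniruling of $h=0$. In other words, the degrees of unirulings obey the recursion (\ref{legendre}) as an inequality.

Over an algebraically closed field the coefficients are themselves $p$-th powers, and this argument gives nothing. We therefore degenerate $X$ to a fibration over a Calabi--Yau variety $Z$. The curves of a uniruling lie in the fibers, and the functions on $Z$ take the place of the indeterminates. The dimension of $Z$ is much smaller than the number of coefficients, so we need a version of the argument which uses few parameters. This is Theorem \ref{thm-relative} below.

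\subsection{Main theorems}

Our first result answers Question \ref{q-generic}. It also applies to complete intersections.

\begin{theorem}\label{thm-generic}
Let $k_0$ be a field of characteristic zero. Let $V\subset\PP^N$ be the generic complete intersection of multidegree $(d_1,\ldots,d_r)$, where $r<N$, over the field generated over $k_0$ by its coefficients. Then the degree of every uniruling of $V$ is divisible by $d_1!\cdots d_r!$. If $\sum d_i<N$, then
\[
u(V)=d_1!\cdots d_r!,
\]
and this degree is attained by a family of lines.
\end{theorem}

Our second result answers Question \ref{q-growth} whenever the dimension is subexponential in the degree.

\begin{theorem}\label{thm-growth}
There is an absolute constant $C$ such that every very general complex hypersurface $X$ of dimension $n\ge2$ and degree $2\le d\le n+1$ satisfies
\begin{equation}\label{growth}
\log u(X)\ \ge\ \log d!-1.6\,d-C\sqrt{d\log n}\,\log d .
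\end{equation}
In particular, the following hold for $d\le n$, both for $u(X)$ and for the least degree of a uniruling of $X$.
\begin{enumerate}
\item If $d\to\infty$ and $\log n=o(d)$, then $u(X)=(d!)^{1-o(1)}$.
\item If $d$ is sufficiently large and $\log n\le d/(\log d)^3$, then
\[
d!/5^d\le u(X)\le d!.
\]
\end{enumerate}
\end{theorem}

Without an upper bound on the dimension, we still obtain a factorial.

\begin{theorem}\label{thm-all-dim}
Let $X$ be a very general complex hypersurface of degree $d\ge4$ and dimension $n\ge41$. Then the degree of every uniruling of $X$ is divisible by $(\lfloor d/2\rfloor-1)!$.
\end{theorem}

\begin{remark}
For $d=100$, Theorem \ref{thm-all-dim} applies throughout the Fano range and gives the divisor $49!>6\cdot10^{62}$. For comparison, $\operatorname{lcm}(1,\ldots,100)<7\cdot10^{40}$.
\end{remark}

The variety $\PP^n$ is ruled, and a smooth curve of genus zero becomes isomorphic to $\PP^1$ over a field extension of degree at most two. This gives the following consequence.

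\begin{corollary}
The bounds of Theorems \ref{thm-growth} and \ref{thm-all-dim} from below apply to the degree of every dominant map $\PP^n\dashrightarrow X$. They also apply to twice the number of curves through a general point in any $(n-1)$-dimensional covering family of rational curves on $X$.
\end{corollary}

\subsection{Complete intersections over function fields}

All three theorems are deduced from one statement about a single prime.

\begin{defn}
Let $\Bbbk$ be an algebraically closed field. A \emph{generic system of type} $(s,c,M;m_1,\ldots,m_r)$, where all entries are positive integers, is a tuple
\[
G_1,\ldots,G_r\in\Bbbk[t_1,\ldots,t_s,x_1,\ldots,x_M]
\]
of the following kind. Each $G_i$ is a linear combination of all monomials of degree at most $c$ in $t$ and at most $m_i$ in $x$. The coefficients of all the $G_i$ together are algebraically independent over the prime field.
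\end{defn}

We allow additional parameters $t_{s+1},\ldots,t_S$ which do not occur in the equations.

\begin{theorem}\label{thm-relative}
Let $p$ be a prime and let $\Bbbk$ be algebraically closed of characteristic $0$ or $p$. Let $G_1,\ldots,G_r$ be a generic system of type $(s,c,M;m_1,\ldots,m_r)$. Put $b=\sum_{i}(\lfloor m_i/p\rfloor+1)$ and assume that
\begin{equation}\label{condition}
c\ge2,\qquad M>r,\qquad s\ge b,\qquad \binom{s-b+1}{c}\ge 2M .
\end{equation}
Then, for any $S\ge s$, the variety $V=\{G_1=\cdots=G_r=0\}\subset\A^M$ over $\Bbbk(t_1,\ldots,t_S)$ satisfies
\[
v_p(u(V))\ \ge\ \sum_{i=1}^r v_p(m_i!).
\]
\end{theorem}

\begin{remark}
The strategy of bounding unirulings by reduction modulo $p$ is due to Koll\'ar \cite{Kol95}, whose obstruction comes from differential forms on a cyclic cover. When $r=1$ and $m_1=p$, our special fiber is a quasilinear hypersurface. The ruledness of these was studied by Totaro \cite{Tot} and Scully \cite{Scu}. Degenerations of hypersurfaces to fibrations with fibers of lower degree are central in \cite{Sch}. The new ingredients here are the descent in Lemma \ref{lemma-descent}, which can be iterated, and the estimate in Lemma \ref{lemma-curve}, which holds for curves of every degree.
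\end{remark}

\subsection{Future directions}

We do not determine the exact value of $u(X)$ over $\CC$. The following questions remain.
\begin{itemize}
\item Is $u(X)$ always divisible by $(d-1)!$? One cannot ask for $d!$ in all degrees, since quadrics are ruled.
\item Does Theorem \ref{thm-growth}(1) hold without the assumption $\log n=o(d)$? In arbitrary dimension, Theorem \ref{thm-all-dim} only gives $u(X)\ge (d!)^{1/2-o(1)}$.
\item What is the uniruling index of the generic hypersurface of degree $d=n+1$? Our lower bound applies, but the lines no longer cover.
\end{itemize}

\section{The specialization of unirulings}

Ruledness is preserved under specialization by a theorem of Matsusaka, see \cite[IV.1.6]{Kol96}. Versions which keep track of degrees are used in \cite{Kol95} and \cite{CS21}. We need a relative version, which we deduce from two results in valuation theory.

In terms of fields, a uniruling of a $k$-variety $V$ is a finite extension $k(V)\subset E(\sigma)$ such that $k\subset E$ and $\sigma$ is transcendental over $E$.

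\begin{defn}
Let $Y$ be a variety over an algebraically closed field $\Bbbk$, and let $t$ be a tuple of rational functions on $Y$. We write $u(Y;t)$ for the greatest common divisor of the degrees of those unirulings $\Bbbk(Y)\subset E(\sigma)$ for which all entries of $t$ lie in $E$.
\end{defn}

If $t:Y\to\A^S$ is dominant, then $u(Y;t)$ is the uniruling index of its generic fiber. If $t$ is empty, then $u(Y;t)=u(Y)$.

The two results that we use are as follows.
\begin{itemize}
\item \emph{The ruled residue theorem} \cite{Ohm}. Let $w$ be a valuation of $L=E(\sigma)$, with residue fields $E_w\subset L_w$. If $L_w$ is not algebraic over $E_w$, then $L_w=E'(\sigma')$ with $E'$ finite over $E_w$ and $\sigma'$ transcendental over $E'$.
\item \emph{The stability theorem}, a special case of \cite[Theorem 1.1]{Kuh}. Let $K$ be finitely generated over an algebraically closed field $\Bbbk$. Let $\nu$ be a valuation of $K$ whose residue fields satisfy $\trdeg(K_\nu/\Bbbk_\nu)=\trdeg(K/\Bbbk)$. Then every finite extension $L/K$ satisfies
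\[
[L:K]=\sum_{w\mid\nu}e_w\,[L_w:K_\nu],
\]
where the positive integers $e_w$ are the ramification indices.
\end{itemize}

A \emph{place} from $\Bbbk$ to an algebraically closed field $\kappa$ is a homomorphism $O\to\kappa$, where $O$ is a valuation ring of $\Bbbk$ and the kernel is the maximal ideal. By Chevalley's theorem, every homomorphism from a subring of $\Bbbk$ to $\kappa$ extends to a place. In particular, suppose that $\operatorname{char}\Bbbk$ is $0$ or $\operatorname{char}\kappa$. Then elements of $\Bbbk$ which are algebraically independent over the prime field can be sent to arbitrary elements of $\kappa$.

\begin{lemma}\label{lemma-spec}
Let $O\to\kappa$ be a place between algebraically closed fields $\Bbbk$ and $\kappa$. Let $f_1,\ldots,f_j\in O[z_1,\ldots,z_a]$ have an irreducible zero set $Y\subset\A^a_{\Bbbk}$. Let $Y_0\subset\A^a_\kappa$ be an irreducible component of the zero set of their reductions, and suppose that the Jacobian matrix has rank $j$ at the generic point of $Y_0$. Then
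\[
u(Y_0;t)\ \text{ divides }\ u(Y;t)
\]
for every subset $t$ of the coordinates.
\end{lemma}

\begin{proof}
The residue field of $O$ is algebraically closed, and $Y_0$ is defined over it. A uniruling over this subfield gives a uniruling of the same degree over $\kappa$. So we may assume that $\kappa$ is the residue field of $O$.

Let $\mathcal Y$ be the $O$-scheme defined by the $f_i$, and let $\eta$ be the generic point of $Y_0$. By the rank condition, some coordinate projection $\mathcal Y\to\A_O^{a-j}$ is \'etale at $\eta$. It sends $\eta$ to the generic point of $\A^{a-j}_\kappa$, where the local ring of $\A_O^{a-j}$ is the ring of the Gauss valuation. A local ring of an \'etale algebra over a valuation ring is a valuation ring. Hence $\mathcal O_{\mathcal Y,\eta}$ defines a valuation $\nu$ of $K=\Bbbk(Y)$ with residue field $\kappa(Y_0)$, and $\dim Y=\dim Y_0=a-j$.

Let $K\subset L=E(\sigma)$ be a uniruling with $t$ in $E$, and let $w$ be an extension of $\nu$ to $L$. Then
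\[
\trdeg(E_w/\kappa)\le\trdeg(E/\Bbbk)=a-j-1<\trdeg(L_w/\kappa).
\]
By the ruled residue theorem, $L_w=E'(\sigma')$, where $E'$ contains $\kappa$ and the residues of $t$. Therefore $u(Y_0;t)$ divides $[L_w:\kappa(Y_0)]$ for each $w$. By the stability theorem it divides $[L:K]$.
\end{proof}

\begin{corollary}\label{cor-spec}
Let $X\subset\PP_\CC^{n+1}$ be a very general hypersurface of degree $d$. Let $\kappa$ be algebraically closed, and suppose that a polynomial of degree at most $d$ defines a smooth irreducible hypersurface $Y\subset\A_\kappa^{n+1}$. Then $u(Y)$ divides $u(X)$.
\end{corollary}

\begin{proof}
Choose a place which sends the coefficients of an affine equation of $X$ to those of $Y$, and apply Lemma \ref{lemma-spec}.
\end{proof}

\begin{lemma}\label{lemma-base-change}
Let $V$ be geometrically integral over a field $k$ of characteristic zero, and let $k'/k$ be a field extension. The degree of any uniruling of $V$ is a sum of degrees of unirulings of $V_{k'}$. In particular, $u(V_{k'})$ divides $u(V)$.
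\end{lemma}

\begin{proof}
A uniruling $W\times\PP^1\dashrightarrow V$ restricts to a finite flat morphism between dense open sets. The scheme $W_{k'}$ is reduced. Each of its components gives a uniruling of $V_{k'}$, and their degrees add up to the original degree.
\end{proof}

\section{Proof of the theorem over function fields}\label{sec:proof}

In this section we prove Theorem \ref{thm-relative}. The argument has three parts.
\begin{itemize}
\item We specialize the equations to polynomials in $t$ and $x_1^p,\ldots,x_M^p$.
\item We show that a rational curve in a fiber forces at least $b$ of the parameters $t_j$ to depend on the others over the field of $p$-th powers (Lemma \ref{lemma-curve}).
\item We convert this dependence into a power of $p$ in the degree, and descend to equations of smaller degree (Lemma \ref{lemma-descent}).
\end{itemize}

\subsection{Degeneration}\label{sec:deg}

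Until Section \ref{sec:conclusion} we assume (\ref{condition}), and also that $m_i\ge p$ for all $i$. We use the following notation.
\begin{itemize}
\item $t=(t_1,\ldots,t_S)$, and $Y\subset\A_\Bbbk^S\times\A_\Bbbk^M$ is the zero scheme of $G_1,\ldots,G_r$. Thus $u(V)=u(Y;t)$.
\item $l_i=\lfloor m_i/p\rfloor\ge1$ and $l=\max_i l_i$. Thus $b=r+\sum l_i$.
\item $H_1,\ldots,H_r$ is a generic system of type $(s,c,M;l_1,\ldots,l_r)$ over an algebraically closed field $\kappa$ of characteristic $p$.
\item $Y_1\subset\A_\kappa^S\times\A_\kappa^M$ is defined by the equations $H_i(t,y)=0$.
\item $Y_0\subset\A_\kappa^S\times\A_\kappa^M$ is defined by the equations $H_i(t,x^p)=0$, where $x^p=(x_1^p,\ldots,x_M^p)$.
\end{itemize}

The monomials of each equation of a generic system include $1$ and all coordinates of $\A^{s+M}$. By Bertini's theorems \cite[Th\'eor\`eme 6.3]{Jou}, the schemes $Y$ and $Y_1$ are smooth and irreducible of dimension $S+M-r$.

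\begin{lemma}\label{lemma-Y0}
The scheme $Y_0$ is irreducible and generically smooth. We have
\[
[\kappa(Y_0):\kappa(Y_1)]=p^M,
\]
and $u(Y_0;t)$ divides $u(Y;t)$.
\end{lemma}

\begin{proof}
The morphism $Y_0\to Y_1$ is a base change of $x\mapsto x^p$. It is a homeomorphism, and it is finite and flat of degree $p^M$. In particular $Y_0$ is irreducible.

We claim that the matrix $(\partial H_i/\partial t_j)$ has rank $r$ at the generic point of $Y_1$. Let the coefficients of the $H_i$ vary. The universal zero scheme is a vector bundle over $\A^{S+M}$, so it is irreducible. The rank is $r$ on an open subset. This subset is not empty, since $s\ge r$ and one can take $H_i=t_i$. The generic point of $Y_1$ maps to the generic point of the universal zero scheme, which proves the claim.

It follows that the Jacobian matrix of the $H_i(t,x^p)$ has rank $r$ at the generic point of $Y_0$. So $Y_0$ is generically smooth, and the extension of function fields has degree $p^M$. Finally, $pl_i\le m_i$. Hence there is a place from $\Bbbk$ to $\kappa$ which sends $G_i(t,x)$ to $H_i(t,x^p)$ for all $i$, and Lemma \ref{lemma-spec} applies.
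\end{proof}

\subsection{Rational curves in the fibers}

The next lemma is where the numerical condition (\ref{condition}) is needed.

\begin{lemma}\label{lemma-curve}
Let $E\supset\kappa$ be a field, let $t_1,\ldots,t_s\in E$, and let $\tau$ be an indeterminate. Let $y(\tau)\in E^p(\tau)^M$ be a nonconstant tuple such that
\[
H_i(t_1,\ldots,t_s,y(\tau))=0\qquad\text{for } i=1,\ldots,r.
\]
Then $[E^p(t_1,\ldots,t_s):E^p]\le p^{s-b}$.
\end{lemma}

\begin{proof}
Put $E_1=E^p(t_1,\ldots,t_s)$ and write $[E_1:E^p]=p^\rho$. Suppose that $\rho\ge s-b+1$. We will show that the coefficients of the $H_i$ are algebraically dependent.

\medskip
\noindent\emph{A Taylor expansion.} After reordering the $t_j$, we have
\[
E_1=E^p(t_1,\ldots,t_\rho)\cong E^p[T_1,\ldots,T_\rho]/(T_1^p-t_1^p,\ldots,T_\rho^p-t_\rho^p).
\]
Let $A$ be the quotient of $E[\epsilon_1,\ldots,\epsilon_\rho]$ by the squares $\epsilon_j^2$ and by all monomials of degree greater than $c$. The squarefree monomials of degree at most $c$ form a basis of $A$. By (\ref{condition}),
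\begin{equation}\label{D-large}
D:=\dim_E A\ \ge\ 1+\rho+\binom{\rho}{c}\ >\ \rho+2M .
\end{equation}
Since $(t_j+\epsilon_j)^p=t_j^p$ in $A$, there is a homomorphism of $E^p$-algebras
\[
\theta:E_1\to A,\qquad \theta(t_j)=t_j+\epsilon_j\quad(1\le j\le\rho).
\]
Write $\theta(t)=(\theta(t_1),\ldots,\theta(t_s))$. Evaluation at $\theta(t)$ maps the polynomials over $E$ of degree at most $c$ onto $A$. Indeed, for $J\subset\{1,\ldots,\rho\}$ it sends $\prod_{j\in J}(T_j-t_j)$ to $\prod_{j\in J}\epsilon_j$.

\medskip
\noindent\emph{A count of parameters.} Let $\Lambda\subset(E^p)^M$ be a finite set of points $y$ such that $H_i(t,y)=0$ for all $i$. Let $h_i$ be the number of independent conditions that $\Lambda$ imposes on polynomials of degree at most $l_i$. Let $\mu$ be the transcendence degree over $\Fbar$ of the field generated by the coordinates of the points of $\Lambda$. We claim that
\begin{equation}\label{count}
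\Big(\sum_{i=1}^r h_i-b+1\Big)D\ \le\ \rho+\mu .
\end{equation}

The field $\kappa$ is perfect, so $\kappa\subset E^p$. Therefore $\theta$ fixes the coefficients of the $H_i$ and the coordinates of the points of $\Lambda$. Applying $\theta$, we get
\begin{equation}\label{linear}
H_i(\theta(t),y)=0\ \text{ in } A,\qquad 1\le i\le r,\quad y\in\Lambda .
\end{equation}
We expand (\ref{linear}) in the monomial basis of $A$ and regard it as a system of linear equations for the vector $\mathbf a$ of coefficients of $H_1,\ldots,H_r$. For each $i$, the corresponding linear map is the tensor product of evaluation at $\theta(t)$ and evaluation on $\Lambda$. So the system has rank $D\sum h_i$.

The system is defined over the subfield $F\subset E$ generated over $\Fbar$ by
\begin{itemize}
\item the elements $t_1,\ldots,t_\rho$;
\item the $D$ coordinates of $\theta(t_j)$, for each of the $s-\rho\le b-1$ indices $j>\rho$;
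\item the coordinates of the points of $\Lambda$.
\end{itemize}
Thus $\trdeg(F/\Fbar)\le\rho+(b-1)D+\mu$. Let $R$ be the number of entries of $\mathbf a$. The vector $\mathbf a$ lies in a linear subspace of codimension $D\sum h_i$ which is defined over $F$, and its entries are algebraically independent over $\Fbar$. Hence
\[
R\ \le\ \trdeg(F(\mathbf a)/\Fbar)\ \le\ \Big(R-D\sum h_i\Big)+\rho+(b-1)D+\mu .
\]
This proves (\ref{count}).

\medskip
\noindent\emph{The choice of $\Lambda$.} Let $U\subset E^p(\tau)$ be the $E^p$-span of $1,y_1(\tau),\ldots,y_M(\tau)$. Since $y(\tau)$ is not constant, $\dim U\ge2$.

Suppose that $\dim U=2$. Then $y(\tau)=\alpha+g(\tau)\beta$, where $\alpha,\beta\in(E^p)^M$, $\beta\ne0$, and $g$ is nonconstant. As $g$ is transcendental over $E$, we have $H_i(t,\alpha+\lambda\beta)=0$ for every $\lambda\in E$. Let $\Lambda$ consist of the points $\alpha+\lambda\beta$ for $l+1$ distinct values $\lambda\in\Fbar$. Then $h_i=l_i+1$ and $\mu\le2M$. So (\ref{count}) gives $D\le\rho+2M$, which contradicts (\ref{D-large}).

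Suppose that $\dim U\ge3$. The nonzero elements of $U$ have at least three different orders at $\tau=0$. Hence the products of $l_i$ such elements have at least $2l_i+1$ different orders. This gives $2l_i+1$ polynomials of degree at most $l_i$ whose values at $y(\tau)$ are linearly independent over $E^p$. The determinant of their values at $y(\lambda_0),\ldots,y(\lambda_{2l_i})$ is then a nonzero rational function of the $\lambda_j$. Since $\Fbar$ is infinite, we can choose $\lambda_0,\ldots,\lambda_{2l}\in\Fbar$, away from the poles of $y$, such that all $r$ determinants are nonzero. Let
\[
\Lambda=\{y(\lambda_0),\ldots,y(\lambda_{2l})\}.
\]
Then $h_i\ge2l_i+1$, so $\sum h_i\ge b+l$. Moreover $\mu\le(2l+1)M$. Now (\ref{count}) gives
\[
(l+1)D\le\rho+(2l+1)M,
\]
which again contradicts (\ref{D-large}).
\end{proof}

\subsection{Frobenius descent}

\begin{lemma}\label{lemma-descent}
The integer $p^{\,l_1+\cdots+l_r}\,u(Y_1;t)$ divides $u(Y_0;t)$.
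\end{lemma}

\begin{proof}
Write $K_0=\kappa(Y_0)=\kappa(t,x)$ and $K_1=\kappa(Y_1)=\kappa(t,x^p)$. Let $K_0\subset L=E(\sigma)$ be a uniruling of degree $e$ with $t_1,\ldots,t_S\in E$. Put $\tau=\sigma^p$ and
\[
L_1=L^p(t_1,\ldots,t_S)=E^p(t_1,\ldots,t_S)(\tau).
\]
Then $K_1\subset L_1$ is a uniruling of $Y_1$, and $t$ lies in its field of constants $E^p(t_1,\ldots,t_S)$. So its degree $e_1$ is divisible by $u(Y_1;t)$. Computing $[L:K_1]$ in two ways and using Lemma \ref{lemma-Y0}, we find
\begin{equation}\label{two-ways}
e\cdot p^M=[L:L_1]\cdot e_1 .
\end{equation}

Since $L/K_0$ is finite, not all $x_j$ lie in $E$. Hence $y=x^p$ is a nonconstant tuple in $L^p=E^p(\tau)$, and Lemma \ref{lemma-curve} applies. It gives
\[
[L_1:L^p]\le p^{s-b}\cdot p^{S-s}=p^{S-b}.
\]
On the other hand, $L$ is finitely generated of transcendence degree $S+M-r$ over the perfect field $\kappa$. Therefore $[L:L^p]=p^{S+M-r}$. It follows that $[L:L_1]$ is a power of $p$ with exponent at least
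\[
M-r+b=M+\sum l_i .
\]
By (\ref{two-ways}), $e$ is divisible by $p^{\sum l_i}e_1$.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

We prove Theorem \ref{thm-relative} by induction on $\sum m_i$. Note that the last two inequalities in (\ref{condition}) are preserved when $b$ or $M$ decreases.

If $m_i<p$ for all $i$, there is nothing to prove. Suppose next that $r\ge2$ and that some degree, say $m_r$, is less than $p$. We specialize $G_r$ to $x_M$, and we specialize the other equations to a generic system of type $(s,c,M-1;m_1,\ldots,m_{r-1})$. This type satisfies (\ref{condition}). Since $v_p(m_r!)=0$, the result follows from Lemma \ref{lemma-spec} and the induction hypothesis.

Finally, suppose that $m_i\ge p$ for all $i$. The type $(s,c,M;l_1,\ldots,l_r)$ satisfies (\ref{condition}), so the induction hypothesis applies to $Y_1$. By Lemma \ref{lemma-Y0}, Lemma \ref{lemma-descent} and (\ref{legendre}),
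\[
v_p(u(Y;t))\ \ge\ \sum_i l_i+v_p(u(Y_1;t))\ \ge\ \sum_i\big(l_i+v_p(l_i!)\big)=\sum_i v_p(m_i!).
\]
This proves Theorem \ref{thm-relative}. \qed

\section{The generic case}\label{sec:generic}

We prove Theorem \ref{thm-generic}. We work in an affine chart, where $V$ is defined by polynomials $f_i(x_1,\ldots,x_N)$ of degree $d_i$. The ground field is $k=k_0(\mathbf a)$, where $\mathbf a$ is the vector of their coefficients.

\subsection{The lower bound}

Choose a generic system of type $(s,2,N;d_1,\ldots,d_r)$ over an algebraically closed field $\Bbbk\supset k_0$. We take $s$ at least as large as the number of entries of $\mathbf a$, and so large that (\ref{condition}) holds for every prime.

Regard the $G_i$ as polynomials in $x$. Their coefficients are polynomials in $t$ whose linear parts are linearly independent. So these coefficients are algebraically independent over $\Bbbk$. They define an embedding $k\subset k'=\Bbbk(t_1,\ldots,t_s)$ under which $f_i$ becomes $G_i$. By Theorem \ref{thm-relative}, the integer $\prod d_i!$ divides $u(V_{k'})$. By Lemma \ref{lemma-base-change}, it divides $u(V)$.

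\subsection{The upper bound}\label{sec:lines}

We recall the classical construction. Put $e=\sum d_i$ and assume that $e<N$. Consider the directions
\[
\xi=(1,\xi_1,\ldots,\xi_e,0,\ldots,0)\in\A^N .
\]
Let $I\subset\A^N_k\times\A^e_k$ be the scheme of pairs $(x,\xi)$ such that $f_i(x+\sigma\xi)$ vanishes identically in $\sigma$ for all $i$. When the coefficients vary, these schemes form a vector bundle over $\A^N\times\A^e$. So $I$ is integral if it is not empty.

Over the generic point $x$ of $V$, the coefficient of $\sigma^j$ in $f_i(x+\sigma\xi)$ is a polynomial of degree $j$ in $\xi_1,\ldots,\xi_e$. For $1\le j\le d_i$ and $1\le i\le r$, these $e$ polynomials have algebraically independent coefficients. By B\'ezout's theorem, $I\to V$ is dominant of degree $\prod d_i!$. Translation along $\xi$ gives an isomorphism
\[
I\cong (I\cap\{x_1=0\})\times\A^1 .
\]
Hence $I\to V$ is a uniruling. This proves Theorem \ref{thm-generic}. \qed

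\medskip
A very general complex hypersurface is a base change of the generic hypersurface with $k_0=\QQ$. So Lemma \ref{lemma-base-change} gives the following.

\begin{corollary}\label{cor-upper}
Let $X$ be a very general complex hypersurface of dimension $n$ and degree $d\le n$. Then $u(X)$ divides $d!$, and $X$ has a uniruling of degree at most $d!$.
\end{corollary}

\section{Estimating the uniruling index of a very general hypersurface}\label{sec:very-general}

\subsection{Fibrations over a base which is not uniruled}

We first turn Theorem \ref{thm-relative} into a statement about complex varieties. We use a base which is not uniruled over $\CC$ but becomes an affine space modulo $p$.

\begin{proposition}\label{prop-base}
Let $p$ be a prime. Let $G_1,\ldots,G_r$ be a generic system over $\CC$ whose type $(s,c,M;m_1,\ldots,m_r)$ satisfies (\ref{condition}). Let $S\ge s$, and let
\[
F_1,\ldots,F_g,\ \phi_1,\ldots,\phi_r\in\ZZ[t_1,\ldots,t_S,z_1,\ldots,z_g]
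\]
satisfy $F_j\equiv z_j \pmod p$. Suppose that the $F_j$ define a smooth irreducible scheme $Z\subset\A_\CC^{S+g}$ of dimension $S$ which is not uniruled. Then
\[
Y=\{G_1=p\phi_1,\ \ldots,\ G_r=p\phi_r\}\subset Z\times\A^M
\]
is smooth and irreducible of dimension $S+M-r$, and
\[
v_p(u(Y))\ge\sum_i v_p(m_i!).
\]
\end{proposition}

\begin{proof}
Let $B$ be the affine space over $\QQ$ of coefficients of the $G_i$, and let $\mathcal U\subset B\times Z\times\A^M$ be the universal family. We can solve the equations for the constant terms, so $\mathcal U$ is an affine bundle over $Z\times\A^M$. In particular it is smooth and irreducible. The generic fiber of $\mathcal U\to B\times Z$ is a generic complete intersection of dimension $M-r\ge1$ in $\A^M$, so it is geometrically irreducible. The variety $Z$ is also geometrically irreducible. Therefore the geometric generic fiber $Y$ of $\mathcal U\to B$ is irreducible of the stated dimension and dominates $Z$. It is smooth by generic smoothness.

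Let $W\times\PP^1\dashrightarrow Y$ be a uniruling. The induced map to $Z$ is dominant. Since $Z$ is not uniruled, this map factors through $W$. Hence $u(Y)=u(Y;t)$.

Now choose a place from $\CC$ to a field of characteristic $p$ which sends $G_1,\ldots,G_r$ to a generic system $\overline G_1,\ldots,\overline G_r$. The equations of $Y$ reduce to
\[
z_1=\cdots=z_g=0,\qquad \overline G_1=\cdots=\overline G_r=0 .
\]
The result follows from Lemma \ref{lemma-spec} and Theorem \ref{thm-relative}.
\end{proof}

\subsection{The bound at one prime}

\begin{theorem}\label{thm-prime}
Let $X$ be a very general complex hypersurface of dimension $n\ge2$ and degree $d\le n+1$. Put $c=\lceil\log_2(2n)\rceil$. For every prime $p$ and every integer $j\ge1$,
\[
v_p(u(X))\ \ge\ r\cdot v_p((pj)!),\qquad\text{where}\quad r=\left\lfloor\frac{d-2c}{(p+1)j+c+1}\right\rfloor-1 .
\]
\end{theorem}

\begin{proof}
We may assume that $r\ge1$. Put
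\[
m=pj,\qquad b=r(j+1),\qquad s=b+2c-1,\qquad M=n-s .
\]
By the definition of $r$, we have $2c+(r+1)(j+1)+(r+1)(m+c)\le d$. Hence
\begin{equation}\label{degree}
s+2+(r+1)(m+c)\le d .
\end{equation}
Since $d\le n+1$, this gives $M>r$. Moreover
\[
\binom{s-b+1}{c}=\binom{2c}{c}\ge2^c\ge2M .
\]
So a generic system $G_1,\ldots,G_r$ over $\CC$ of type $(s,c,M;m,\ldots,m)$ satisfies (\ref{condition}).

Take $S=s+r$ and $g=1$. Consider the polynomials
\[
F=z+pF'(t_1,\ldots,t_S,z),
\]
where $F'$ has integer coefficients, degree at most $s+2$ in $(t_1,\ldots,t_s,z)$, and degree at most $r+1$ in $(t_{s+1},\ldots,t_S)$. These polynomials are Zariski dense among all polynomials of this bidegree. So we can choose $F$ to define a smooth irreducible hypersurface of bidegree $(s+2,r+1)$ in $\PP^{s+1}\times\PP^r$. Its canonical bundle is trivial. Hence its affine part $Z$ is not uniruled.

We apply Proposition \ref{prop-base} with $\phi_i=t_{s+i}$. It gives a smooth irreducible variety $Y$ with $v_p(u(Y))\ge r\,v_p(m!)$. Eliminating $t_{s+1},\ldots,t_S$ identifies $Y$ with the hypersurface
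\[
F(t_1,\ldots,t_s,\ G_1/p,\ldots,G_r/p,\ z)=0
\]
in $\A^{s+1+M}=\A^{n+1}$. Each $G_i$ has total degree at most $m+c$. By (\ref{degree}), this hypersurface has degree at most $d$. We conclude by Corollary \ref{cor-spec}.
\end{proof}

\subsection{Summation over the primes}

We now prove Theorem \ref{thm-growth}. Keep $c=\lceil\log_2(2n)\rceil$ and put
\[
P=\sqrt{cd}=O\big(\sqrt{d\log n}\big).
\]
Since $X$ is uniruled, $u(X)\ge1$. So (\ref{growth}) holds for a suitable $C$ when $d$ is bounded, and also when $c>d/100$. We may therefore assume that $d$ is large and that $c\le P\le d/10$. All error terms below are uniform in $n$. We will use the inequality
\begin{equation}\label{shrink}
\frac{d-2c}{1+2c/P}\ \ge\ d-2c-\frac{2cd}{P}\ \ge\ d-4P .
\end{equation}
Put $\Delta_p=v_p(d!)-v_p(u(X))$. Then
\[
\log d!-\log u(X)\le\sum_{p\le d}\Delta_p\log p .
\]

\subsubsection{The primes $P<p\le d$}
We take $j=1$ in Theorem \ref{thm-prime}. We have $p+c+2\le p(1+2c/P)$. Put $d_1=\lfloor d-4P\rfloor$. By (\ref{shrink}), and since $p^2>d$,
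\[
v_p(u(X))\ge\lfloor d_1/p\rfloor-1=v_p(d_1!)-1 .
\]
The prime number theorem now gives
\begin{equation}\label{large}
\sum_{P<p\le d}\Delta_p\log p\ \le\ \log\frac{d!}{d_1!}+\sum_{p\le d}\log p\ \le\ d+o(d)+O(P\log d).
\end{equation}

\subsubsection{The primes $p\le P$}
We take $j=\lceil P/p\rceil$, so that $m=pj$ lies between $P$ and $2P$. Then
\[
(p+1)j+c+1\le\frac{p+1}{p}\,m\,(1+2c/P).
\]
By (\ref{shrink}), the integer $r$ of Theorem \ref{thm-prime} satisfies
\[
rm\ \ge\ \frac{p}{p+1}(d-4P)-2m\ \ge\ \frac{pd}{p+1}-8P .
\]
Write $v_p(m!)/m=1/(p-1)-\eta_p$. Since $p$ divides $m$, Legendre's formula gives
\[
0\le\eta_p\le\min\left(\frac1{p(p-1)},\ \frac{1+\log_2m}{m}\right).
\]
As $m\ge\sqrt d$, dominated convergence shows that $\sum_{p\le P}\eta_p\log p=o(1)$. By Theorem \ref{thm-prime},
\[
v_p(u(X))\ \ge\ \frac{pd}{p^2-1}-d\eta_p-\frac{8P}{p-1}.
\]
We also have $v_p(d!)\le d/(p-1)$ and $\sum_{p\le P}(\log p)/(p-1)=O(\log d)$. Therefore
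\begin{equation}\label{small}
\sum_{p\le P}\Delta_p\log p\ \le\ d\sum_p\frac{\log p}{p^2-1}+o(d)+O(P\log d).
\end{equation}

\subsubsection{The total}
The coefficient of $d$ in the sum of (\ref{large}) and (\ref{small}) is
\[
1+\sum_p\frac{\log p}{p^2-1}=1-\frac{\zeta'(2)}{\zeta(2)}=1.569\ldots<1.6 .
\]
This proves (\ref{growth}).

If $\log n=o(d)$, then the last term of (\ref{growth}) is $o(d\log d)$. If $\log n\le d/(\log d)^3$, then it is $o(d)$, and we note that $1.6<\log5$. This gives the lower bounds in (1) and (2). The upper bounds follow from Corollary \ref{cor-upper}. \qed

\section{Proof of Theorem \ref{thm-all-dim}}

In Section \ref{sec:very-general}, each parameter $t_j$ used up one unit of the degree. To remove the restriction on $n$, we use a base which is cut out by quadrics and deform to its normal cone. The equations of the base then become coordinates on the fibers. The device of replacing an equation by a new variable appears in Mori's degeneration of a hypersurface to a cyclic cover \cite[Section 5]{Kol95}. For degenerations of bounded degree and unbounded dimension in the stable rationality problem, see \cite{Hot} and \cite{BBPZ}.

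We may assume that $d\le n+1$, since otherwise $X$ has no uniruling. Put $m=\lfloor d/2\rfloor-1\ge1$ and fix a prime $p$. We show that $v_p(u(X))\ge v_p(m!)$.

\begin{itemize}
\item[{\bf Step 1}] The numerical condition. Put $s=\lfloor n/2\rfloor$, $M=n+1-s$ and $b=\lfloor m/p\rfloor+1$. Since $m\le(n-1)/2$, we have
\[
s-b+1\ge\frac{n-1}4,\qquad 2M\le n+3 .
\]
For $n\ge41$ we have $(n-1)(n-5)\ge32(n+3)$. Hence $\binom{s-b+1}{2}\ge2M$, and the type $(s,2,M;m)$ satisfies (\ref{condition}). Let $G(t,x)$ be a generic system of this type over $\CC$.

\item[{\bf Step 2}] The base. Put $g=s+1$, and note that $g\le M$. Consider
\[
F_j=z_j+p\,q_j(t_1,\ldots,t_s,z_1,\ldots,z_g),\qquad j=1,\ldots,g,
\]
where the $q_j$ have integer coefficients and degree at most two. Such tuples are Zariski dense among all tuples of quadratic polynomials. So we can choose the $F_j$ to define a smooth complete intersection of $g$ quadrics in $\PP^{2g-1}$. It is irreducible of dimension $s$, and its canonical bundle is trivial. Hence its affine part $Z$ is not uniruled.

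\item[{\bf Step 3}] The special fiber. We apply Proposition \ref{prop-base} with $S=s$, $r=1$ and $\phi_1=0$. It shows that
\[
Y=\{F_1=\cdots=F_g=0,\ G(t,x)=0\}\subset\A^{s+g+M}
\]
is smooth and irreducible of dimension $n$, and that $v_p(u(Y))\ge v_p(m!)$.

\item[{\bf Step 4}] The deformation. Over an algebraic closure $\Bbbk$ of $\CC(\varepsilon)$, put
\[
Y_\varepsilon=\{F_1=\varepsilon x_1,\ \ldots,\ F_g=\varepsilon x_g,\ G(t,x)=0\}\subset\A^{s+g+M}.
\]
Eliminating $x_1,\ldots,x_g$ identifies $Y_\varepsilon$ with the hypersurface
\[
G(t,\ F_1/\varepsilon,\ldots,F_g/\varepsilon,\ x_{g+1},\ldots,x_M)=0
\]
in the affine space with coordinates $t,z,x_{g+1},\ldots,x_M$. This space has dimension $s+M=n+1$, and the equation has degree at most $2+2m\le d$.

The coefficients of $G$ are algebraically independent over $\QQ(\varepsilon)$. So $Y_\varepsilon$ is a generic member of a linear system defined over $\QQ(\varepsilon)$. This system contains $1,t_1,\ldots,t_s$. It therefore has no base points, and its image has dimension at least two. By Bertini's theorems in characteristic zero, $Y_\varepsilon$ is smooth and irreducible.

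\item[{\bf Step 5}] Specialization. By Corollary \ref{cor-spec}, $u(Y_\varepsilon)$ divides $u(X)$. Choose a place from $\Bbbk$ to $\CC$ which is the identity on $\CC$ and sends $\varepsilon$ to $0$. By Lemma \ref{lemma-spec}, $u(Y)$ divides $u(Y_\varepsilon)$. Together with Step 3, this gives $v_p(u(X))\ge v_p(m!)$.
\end{itemize}

Since $p$ was arbitrary, $m!$ divides $u(X)$. \qed

\begin{thebibliography}{BBPZ26}

\bibitem[BBPZ26]{BBPZ}
C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka, and Z.~Zhang,
\emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CL17]{CL}
A.~Chatzistamatiou and M.~Levine,
\emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[CS20]{CS20}
N.~Chen and D.~Stapleton,
\emph{Fano hypersurfaces with arbitrarily large degrees of irrationality}, Forum Math. Sigma \textbf{8} (2020), e24.

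\bibitem[CS21]{CS21}
N.~Chen and D.~Stapleton,
\emph{Rational endomorphisms of Fano hypersurfaces}, arXiv:2103.12207.

\bibitem[Fia26]{Fia}
E.~Fiammengo,
\emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem[Hot26]{Hot}
J.~Hotchkiss,
\emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[Jou83]{Jou}
J.-P.~Jouanolou,
\emph{Th\'eor\`emes de Bertini et applications}, Progress in Mathematics, vol.~42, Birkh\"auser, Boston, 1983.

\bibitem[Kol95]{Kol95}
J.~Koll\'ar,
\emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar,
\emph{Rational curves on algebraic varieties}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3), vol.~32, Springer, Berlin, 1996.

\bibitem[Kuh10]{Kuh}
F.-V.~Kuhlmann,
\emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. \textbf{362} (2010), 5697--5727.

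\bibitem[LS24]{LS}
J.~Lange and S.~Schreieder,
\emph{On the rationality problem for low degree hypersurfaces}, arXiv:2409.12834.

\bibitem[Ohm83]{Ohm}
J.~Ohm,
\emph{The ruled residue theorem for simple transcendental extensions of valued fields}, Proc. Amer. Math. Soc. \textbf{89} (1983), 16--18.

\bibitem[Sch21]{Sch}
S.~Schreieder,
\emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Scu13]{Scu}
S.~Scully,
\emph{Rational maps between quasilinear hypersurfaces}, Compos. Math. \textbf{149} (2013), 333--355.

\bibitem[Tot08]{Tot}
B.~Totaro,
\emph{Birational geometry of quadrics in characteristic 2}, J. Algebraic Geom. \textbf{17} (2008), 577--597.

\end{thebibliography}

\end{document}
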